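\documentclass[leqno]{amsart}

\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Periodic families in the Hurewicz image of $EO_{p-1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 55Q45, 55Q51; Secondary 55P42, 55P43.}
\keywords{stable homotopy groups of spheres, higher real $K$-theory, infinite descent method}

\begin{abstract}
We prove that, at every odd prime $p$, the higher real $K$-theory $EO_{p-1}$ detects $v_{p-1}$-periodic families in the stable homotopy groups of spheres. Its Hurewicz image, which had been suspected to be finite for $p\geqslant 5$, is therefore nonzero in a set of degrees of positive density. We also determine the odd filtrations in which such families occur. The families start in the stable homotopy of $K(\Z/p,p-1)$ and are carried to the sphere by the method of infinite descent.
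\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime, and put $n=p-1$ and $q=2p-2$. Let $E$ be the Morava $E$-theory of the Honda formal group of height $n$ over $\F=\F_{p^n}$. The stabilizer group contains a maximal finite subgroup $G=C_p\rtimes C_{n^2}$, and $EO_{p-1}=E^{hG}$ is the higher real $K$-theory of Hopkins and Miller. Its homotopy is computed by the homotopy fixed point spectral sequence ($HFPSS$), whose $E_2$-term is, modulo transfers,
\[
\F[\alpha,\beta,\Delta^{\pm1}]/(\alpha^2),\qquad |\alpha|=(1,q),\quad |\beta|=(2,pq),\quad |\Delta|=(0,npq).
\]
The \emph{Hurewicz image} of $EO_{p-1}$ is the image of $\pi_*S^0\to\pi_*EO_{p-1}$. Throughout, we consider it in positive degrees.

A \emph{$v_n$-periodic family} is a sequence of elements $\pi\circ v^t\circ y\in\pi_*S^0$, $t\geqslant0$. Here $v$ is a $v_n$ self map of a finite complex $F$ of type $n$, $y\in\pi_*F$, and $\pi$ is a map $F\to S^0$. Real $K$-theory and its analogues are expected to be useful because they detect such families. Earlier work gives the following picture.

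Adams \cite{Adams} showed that $KO$ detects $v_1$-periodic families at the prime $2$.

Behrens, Mahowald and Quigley \cite{BMQ} determined the Hurewicz image of $tmf$ at the prime $2$. Belmont and Shimomura \cite{BS} did so at the prime $3$, and it follows that the Hurewicz image of $EO_2$ is infinite.

Ravenel \cite{Rav78} showed that the cohomology of $C_p$ detects all the classes $\beta_{p^i/p^i}$ of the Adams--Novikov $E_2$-term. He used this to prove that they do not survive for $p\geqslant5$ and $i\geqslant1$.

For $p\geqslant5$, the work of Ravenel \cite{green} and Nave \cite{Nave} shows that $EO_{p-1}$ detects $\alpha_1$, $\beta_1$, and the elements represented by $\alpha_1\beta_{p/p}\beta_1^{j-1}$ for $1\leqslant j\leqslant p-2$. These generate only a finite part of $\pi_{>0}EO_{p-1}$.

Chatham, Hu and Opie \cite[\S2.2.3]{CHO} record that for $p\geqslant5$ the Hurewicz image ``is not known to be infinite, and in fact is widely suspected to be finite''; see also \cite{BB}. R.~Cohen's elements \cite{Cohen} are natural candidates for further members of the image, but their degrees grow exponentially, and we do not use them. We show that the image contains whole periodic families.

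\medskip
{\bf Theorem A} {\it Let $p$ be an odd prime. There are integers $m$ and $\ell>0$ and a $v_{p-1}$-periodic family $\omega_t\in\pi_*S^0$, $t\geqslant0$, with the following property. For $0\leqslant i\leqslant (p-3)/2$, the image of $\beta_1^i\omega_t$ in $\pi_*EO_{p-1}$ is nonzero and is detected by a unit multiple of}
\[
\alpha\beta^{\,i+(p-1)/2}\Delta^{m+t\ell}.
\]

{\bf Remark:} {\it The elements are already nonzero in $\pi_*E^{hC_p}$. They are therefore detected by $E^{hG'}$ for every closed subgroup $G'$ of the extended stabilizer group that contains $C_p$. The theorem is new for $p\geqslant5$.}

\medskip
A power operation then gives elements of even degree.

\medskip
{\bf Theorem B} {\it For $t\geqslant0$ and $p(p-1)/2<j\leqslant(p-1)^2$, the Hurewicz image of $EO_{p-1}$ contains a nonzero element detected by a unit multiple of $\beta^j\Delta^{p(m+t\ell)}$.}

\medskip
The range of filtrations in Theorem A is the largest possible.

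\medskip
{\bf Corollary C} {\it The Hurewicz image of $EO_{p-1}$ is nonzero in an infinite arithmetic progression of odd degrees, and in one of even degrees. An odd number $s$ is the filtration of the nonzero image of a member of a $v_{p-1}$-periodic family if and only if $p\leqslant s\leqslant2p-3$.}

\medskip
The method of \cite{BMQ} is to lift a detected element to a complex of type $n$ and then apply a self map. At height $p-1$ such a lift is hard to find. The relevant Smith--Toda complexes do not exist \cite{Nave}, and a $K(n)$-local lift need not come from a finite complex \cite{BHLS}. We start instead with an element of $\pi_*K(\Z/p,n)$. This lifts to a complex of type $n$ for free, since the space is acyclic below height $n$. Our element is closely related to the bottom class of $K(\Z,n+1)$ studied by Westerland \cite{West}. It lies in a summand $Z$ which is one of the Picard elements of Carmeli, Schlank and Yanovski \cite{CSY2}.

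To pass from $Z$ to the sphere we must show that a power of a certain homology class $x$ survives. For $n=2$ this class is the analogue of Ausoni's higher Bott element \cite{Aus}. Here we follow Hong and Wang \cite{HW}. They proved the survival of $\beta_{p^2/p^2-1}$ by Ravenel's method of infinite descent \cite[Chapter 7]{green}, passing from the $p$-cell skeleton of Ravenel's spectrum $T(1)$ to the sphere and examining the one degree where an obstruction can lie. We descend through every stage of the tower $X(k)$, using skeleta with $p^j$ cells. For large $j$ the obstruction vanishes for degree reasons. The skeleta come from \cite{DHS}, and the thick subcategory arguments are adapted from \cite[\S3]{HS}.

Section 2 collects the facts we need on $EO_{p-1}$ and $K(\Z/p,n)$, and defines $x$. Section 3 carries out the descent. In Section 4 we construct an element of $\pi_*K(\Z/p,n)$ and show that it is detected in filtration $p$. Section 5 combines these results.

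\section{The Hopkins--Miller theorem and the Hopf ring of $K(\Z/p,*)$}

All spectra are $p$-local, and a pointed space also denotes its suspension spectrum. From now on $T(i)$ denotes a $v_i$-telescope. We write $L_i^f$ for localization at $T(0)\vee\cdots\vee T(i)$ and $C_i^f$ for the fibre of the localization map. The functor $L_i^f$ is smashing, $C_i^fS^0$ is a filtered colimit of finite spectra of type $>i$, and $L_i^fF=v^{-1}F$ for $F$ finite of type $i$ \cite{Miller}.

Put $E^h=E^{hC_p}$. Let $\m\subset E_0$ be the maximal ideal and let $\kappa=E/\m$. This is a $2$-periodic form of $K(n)$, with $\kappa_*=\F[u^{\pm1}]$, $|u|=2$ and $v_n=u^{p^n-1}$. The group $C_p$ acts trivially on $E_*/\m$.

For a spectrum $Y$ put $E^\vee_*Y=\pi_*L_{K(n)}(E\wedge Y)$. The $HFPSS$ has the form
\begin{equation}\label{ss}
H^s(C_p;E^\vee_tY)\Longrightarrow\pi_{t-s}\bigl(L_{K(n)}(E\wedge Y)\bigr)^{hC_p}.
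\end{equation}
The \emph{filtration} of an element of $\pi_*Y$ is that of its image in the abutment. A \emph{leading term} is a representative in the $E_2$-term. Under equivariant pairings, filtrations add and leading terms multiply by the cup product.

The central subgroup $\mu_{p-1}$ of the stabilizer group acts on $E_{2t}$ through the $t$-th power of a faithful character. For $Y=S^0$ and $Y=S^0/p$ this forces $d_r=0$ for $2\leqslant r<2p-1$. Thus in these two cases
\begin{equation}\label{sparse}
\text{no nonzero class of filtration $s\leqslant2p-2$ is a boundary.}
\end{equation}
As $[G:C_p]$ is prime to $p$, the $HFPSS$ for $EO_{p-1}$ is a retract of that for $E^h$.

\begin{theorem}[Hopkins--Miller; see \cite{Nave, Heard}]\label{HM}\
\begin{enumerate}
\item[(a)] Modulo transfers, which lie in filtration $0$, one has
\[
H^*(C_p;E_*)=\F[\alpha,\beta,\delta^{\pm1}]/(\alpha^2),\qquad|\delta|=(0,2p),\quad\Delta=\delta^{n^2}.
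\]
The class $\beta$ is the leading term of $\beta_1$. It is the product of a generator of $H^2(C_p;\Z)$ and an invariant unit of $E_*$.
\item[(b)] $\pi_*E^h$ is a $W(\F)$-algebra and contains a unit $\varpi$ of degree $2p^2$.
\item[(c)] In the $HFPSS$ for $EO_{p-1}$, no unit multiple of $\beta^j\Delta^i$ with $0<j\leqslant n^2$ is a boundary, and $E_\infty^{s,*}=0$ for odd $s>2p-3$.
\item[(d)] The norm map $E_{hC_p}\to E^h$ is an equivalence.
\end{enumerate}
\end{theorem}

Let $B_i=K(\Z/p,i)$ and $B=B_1$, and let $A$ be the connective $E_\infty$-ring $\Sigma^\infty_+B_n=S^0\vee B_n$. We write $*$ for the Pontryagin product and $\circ$ for the product induced by the cup product $B_i\wedge B_j\to B_{i+j}$.

Let $H=H\F_p$, and let $P=P(n)$ be the $MU$-module with $P_*=BP_*/(p,v_1,\dots,v_{n-1})$. Since $p$ is odd, $P$ is a homotopy commutative ring spectrum \cite{Str}. It has ring maps to $\kappa$ and to $K(i)$ for $n\leqslant i\leqslant\infty$, where $K(\infty)=H$. For connective $Y$, the map $P_*Y\to H_*Y$ is bijective in degrees less than $2(p^n-1)$.

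Let $\gamma_i\in H_{2i}B$ be dual to the $i$-th power of the Euler class $y$. We use the same name for the corresponding class in $K(n)_{2i}B$ or $\kappa_{2i}B$ when $i<p^n$. Define
\[
x=\gamma_1\circ\gamma_p\circ\cdots\circ\gamma_{p^{n-1}}\in H_dA=P_dA,\qquad d=\frac{2(p^n-1)}{p-1}.
\]

\begin{theorem}\label{EM}\
\begin{enumerate}
\item[(a)] {\rm(Ravenel--Wilson \cite{RW})} The algebra $K(n)_*(B_+)$ is generated by the $\gamma_{p^i}$ with $0\leqslant i<n$. Moreover, $n$ being even, $K(n)_*A=K(n)_*[x]/(x^p+v_nx)$.
\item[(b)] {\rm(Carmeli--Schlank--Yanovski \cite{CSY1})} The space $B_n$ is $T(i)$-acyclic for $i<n$, and $L_{T(n)}A$ is dualizable in the $T(n)$-local category.
\end{enumerate}
\end{theorem}

The action of $\F_p^\times$ splits the $p$-complete spectrum $B_n$ into $p-1$ eigensummands. Let $Z$ be the summand of \emph{weight one}, on which $\lambda\in\F_p^\times$ acts by its Teichm\"uller lift. Since $\lambda_*\gamma_1=\lambda\gamma_1$, we have $\lambda_*x=\lambda x$. Hence every $x^{p^a}$ has weight one, and $K(n)_*Z$ is free of rank one on any of these powers.

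\begin{lemma}\label{alt}
Let $h_1,\dots,h_{n-1}$ be classes of even degree in the reduced $H$-homology or $\kappa$-homology of $B$. Then $\gamma_1\circ h_1\circ\cdots\circ h_{n-1}$ is alternating in the $h_i$. It vanishes if some $h_i$ is $\gamma_1$ or is a $*$-product of two reduced classes.
\end{lemma}

\begin{proof}
Transposing two factors of $B^{\wedge n}$ changes the cup product by $[-1]\colon B_n\to B_n$. This map negates any product with a factor $\gamma_1$. So the product is alternating in all $n$ factors. Since $\gamma_1$ is primitive, the distributive law gives $\gamma_1\circ(h'*h'')=0$ for reduced $h'$ and $h''$.
\end{proof}

\begin{lemma}\label{prim}
The two images of $x$ in $\pi_d(P\wedge P\wedge A)$ differ by a nilpotent element.
\end{lemma}

\begin{proof}
In degrees at most $d$ we may replace $P$ by $H$. The two images are then $1\otimes x$ and the coaction $\psi(x)$ of the dual Steenrod algebra. Work modulo the $\tau_i$. Then $\psi(\gamma_1)\equiv1\otimes\gamma_1$, and $\psi(\gamma_{p^i})$ is $1\otimes\gamma_{p^i}$ plus terms involving $\gamma_l$ with $0<l<p^i$. The $\gamma_l$ span a divided power algebra, so $\gamma_l$ is decomposable unless $l$ is a power of $p$.

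By Lemma \ref{alt}, $\psi(x)$ is therefore congruent to $x$ times the determinant of a unipotent triangular matrix. So $\psi(x)-1\otimes x$ is a sum of products each having a factor of odd degree. Such a sum is nilpotent in the graded commutative $\F_p$-algebra $\pi_*(P\wedge P\wedge A)$.
\end{proof}

\begin{lemma}\label{chi}
There is a $C_p$-equivariant map of $E_\infty$-$E$-algebras $\chi\colon L_{K(n)}(E\wedge A)\to E$ such that $\chi(x)$ is a unit of $\kappa_*$.
\end{lemma}

\begin{proof}
Put $L=L_{K(n)}(E\wedge A)$. By Theorem \ref{EM}(a) and \cite[Proposition 8.4]{HoSt}, $\pi_*L$ is even and $\pi_0L$ is a finite free $E_0$-algebra. Its reduction is $\F[\bar x]/(\bar x^p+\bar x)$, where $\bar x=u^{-d/2}x$. The polynomial has $p$ distinct roots in $\F_{p^2}\subset\F$. By Hensel's lemma, $\pi_0L$ is a product of $p$ copies of $E_0$.

The group $C_p$ permutes the factors. It fixes the one with $\bar x=0$, which corresponds to the augmentation, so it fixes all of them. Let $e$ be the idempotent of a factor with $\bar x\neq0$. The unit $E\to L[e^{-1}]$ is an equivariant equivalence, and we take $\chi$ to be $L\to L[e^{-1}]\simeq E$.
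\end{proof}

We also write $\chi$ for the resulting ring map $A\to E^h$ and for its restriction to $Z$.

\section{Descent along the tower $X(k)$}

In this section $F$ is a finite complex of type $n$, and $\End(F)=DF\wedge F$. Our aim is the following statement.

\begin{proposition}\label{self}
For some $a\geqslant0$ there is an element $f\in\pi_{dp^a}(\End(F)\wedge A)$ whose Hurewicz image in $P_*(\End(F)\wedge A)$ is $1\wedge x^{p^a}$.
\end{proposition}

We say that a spectrum, finite or not, has \emph{type $\geqslant n$} if it is $K(i)$-acyclic for $0\leqslant i<n$. We use the nilpotence theorem in the form \cite[Theorem 3]{HS}: a homotopy class of a ring spectrum is nilpotent if its $K(i)$-Hurewicz image is nilpotent for all $0\leqslant i\leqslant\infty$.

Let $R$ be a \emph{pointed} $A$-module, that is, one with a chosen element $1\in\pi_0R$. We call $f\in\pi_{dp^a}R$ an \emph{$x$-element} if its Hurewicz image in $P_*R$ is $x^{p^a}\cdot1$. Pointed $A$-linear maps preserve $x$-elements. In an associative $A$-algebra, the $p$-th power of an $x$-element is an $x$-element.

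\begin{lemma}\label{unique}\
\begin{enumerate}
\item[(a)] Let $R$ be a ring spectrum of type $\geqslant n$. If $f,g\in\pi_*R$ commute and $f-g$ is nilpotent, then $f^{p^i}=g^{p^i}$ for large $i$.
\item[(b)] Let $R_1$ and $R_2$ be associative $A$-algebras of type $\geqslant n$ with $x$-elements $f_1$ and $f_2$ of the same degree. Then $f_1^{p^i}\wedge1=1\wedge f_2^{p^i}$ in $\pi_*(R_1\wedge_AR_2)$ for large $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $R$ is rationally trivial, $p$ is nilpotent in $\pi_0R$. Part (a) follows by expanding $(g+(f-g))^{p^i}$. In (b), the elements $f_1\wedge1$ and $1\wedge f_2$ commute and have the same $P$-Hurewicz image. Their difference dies in $K(i)$-homology for every $i$, so it is nilpotent and (a) applies.
\end{proof}

For a spectrum $Y$ let $\E(Y)=\End_A(A\wedge Y)$. We call $Y$ \emph{periodic} if $\E(Y)$ has type $\geqslant n$ and contains an $x$-element.

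\begin{lemma}\label{thick}
The periodic spectra form a thick subcategory.
\end{lemma}

\begin{proof}
Suspensions are clear. If $Y'$ is a retract of $Y$, then $\E(Y')$ is a retract of $\E(Y)$ by a pointed retraction.

Let $Y_1\to Y_2\xrightarrow{b}Y_3\xrightarrow{c}\Sigma Y_1$ be a cofibre sequence with $Y_1$ and $Y_2$ periodic. For $i,j\in\{1,2\}$, the spectrum $\Hom_A(A\wedge Y_i,A\wedge Y_j)$ is a module over $\E(Y_j)\wedge_A\E(Y_i)^{op}$. These spectra thus have type $\geqslant n$, and so does $\E(Y_3)$, which is built from them.

By Lemma \ref{unique}(b) we can choose $x$-elements $f_1$ and $f_2$ of the same degree $dp^a$ which commute with $Y_1\to Y_2$. Complete them to a map of cofibre sequences by $f_3\in\pi_*\E(Y_3)$. Let $\nu\in P_*\E(Y_3)$ be the Hurewicz image of $f_3$ minus $x^{p^a}$. Then $\nu b=0$ and $c\nu=0$. By exactness $\nu=\nu'c=b\nu''$ for some $\nu'$ and $\nu''$, so $\nu^2=\nu'cb\nu''=0$. The class $x$ is central in the $\F_p$-algebra $P_*\E(Y_3)$. Hence $f_3^p$ is an $x$-element.
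\end{proof}

For every $Y$, the unit of $\E(Y\wedge F)$ factors through $\End(F)$, so $\E(Y\wedge F)$ has type $\geqslant n$. If $X$ is a ring spectrum, multiplication gives a pointed $A$-linear map $X\wedge\End(F)\wedge A\to\E(X\wedge F)$. Restriction along $F\to X\wedge F$ gives one in the other direction. Therefore
\begin{equation}\label{crit}
X\wedge F\text{ is periodic}\iff X\wedge\End(F)\wedge A\text{ contains an $x$-element.}
\end{equation}

Let $X(k)$ be Ravenel's Thom spectrum over $\Omega SU(k)$. There is a tower of associative rings
\[
S^0=X(1)\to X(2)\to\cdots\to X(k)\to\cdots\to MU,
\]
and the connectivity of $X(k)\to MU$ tends to infinity.

\begin{lemma}\label{start}
$X(k)\wedge F$ is periodic for large $k$.
\end{lemma}

\begin{proof}
By Lemma \ref{prim}, $x^{p^a}\in\pi_*(P\wedge A)$ is an $x$-element for large $a$. The spectrum $P$ has type $\geqslant n$, and multiplication gives a pointed map $P\wedge A\to\E(P)$. So $P$ is periodic.

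As $F$ has type $n$, the elements $v_0=p,v_1,\dots,v_{n-1}$ act nilpotently on the $MU$-module $MU\wedge F$ \cite[\S2]{Rav84}. This module is therefore a retract of $MU/(v_0^e,\dots,v_{n-1}^e)\wedge F$ for large $e$. So it lies in the thick subcategory generated by $MU/(v_0,\dots,v_{n-1})$. Applying $BP\wedge_{MU}-$, we find that $BP\wedge F$ lies in the thick subcategory generated by $P$. It is periodic by Lemma \ref{thick}.

By \eqref{crit} and the unital map $BP\to MU$, the spectrum $MU\wedge\End(F)\wedge A$ contains an $x$-element. Since $\End(F)\wedge A$ is bounded below, replacing $MU$ by $X(k)$ for large $k$ changes neither homotopy nor $P$-homology in that degree. Now apply \eqref{crit} again.
\end{proof}

Fix $k\geqslant1$ and write $X=X(k)$ and $X'=X(k+1)$. The fibration $\Omega SU(k)\to\Omega SU(k+1)\to\Omega S^{2k+1}$ exhibits $X'$ as the colimit of a local system of left $X$-modules over $\Omega S^{2k+1}$, with fibre $X$ (see \cite{DHS, Bea}). Thus $X'$ has one $X$-cell in each dimension $2ki$, and
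\[
\pi_*(H\Z_{(p)}\wedge_XX')\cong H_*(\Omega S^{2k+1};\Z_{(p)})=\Z_{(p)}[t],\qquad|t|=2k,
\]
with $t$ primitive.

For $j\geqslant0$ let $\iota\colon X_j\to X'$ be the $X$-skeleton with cells $1,t,\dots,t^{p^j-1}$. The ring $\pi_*(MU\wedge X)$ is even and all cells are even. It follows that
\begin{equation}\label{free}
\text{$MU\wedge\iota$ is a split inclusion of free $MU\wedge X$-modules.}
\end{equation}

The James splitting gives a stable map $\Omega S^{2k+1}_+\to S^{2kp^j}$ of degree one on $t^{p^j}$. Composing it with the Thom diagonal gives an $X$-linear map
\[
r\colon X'\to X'\wedge\Omega S^{2k+1}_+\to\Sigma^{2kp^j}X',\qquad r_*(t^i)=\binom{i}{p^j}t^{i-p^j}.
\]
The composite $r\iota$ is null for dimension reasons, so $r$ induces $\bar r\colon X'/X_j\to\Sigma^{2kp^j}X'$. For $p^j\leqslant i<2p^j$ the binomial coefficient is $1$ modulo $p$. By the Hurewicz theorem for $X$-modules,
\begin{equation}\label{conn}
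\text{the fibre of $\bar r$ has no homotopy below degree $4kp^j-1$.}
\end{equation}

\begin{lemma}\label{gen}
$X$ lies in the thick subcategory of $X$-modules generated by $X_j$.
\end{lemma}

\begin{proof}
The finite localization of $X$-modules away from the compact module $X_j$ is extension of scalars along a ring map $X\to LX$ \cite{Dwyer}. In particular $LX\wedge_XX_j=0$. By \eqref{free}, $MU\wedge LX\wedge_XX_j$ is a nonempty sum of suspensions of $MU\wedge LX$. Hence $MU\wedge LX=0$, and $LX=0$ by the nilpotence theorem \cite{DHS}. So $X$ lies in the localizing subcategory generated by $X_j$. Being compact, it lies in the thick one \cite{Nee}.
\end{proof}

\begin{lemma}\label{step}
If $X'\wedge F$ is periodic, then so is $X\wedge F$.
\end{lemma}

\begin{proof}
Put $M'=X'\wedge F\wedge A$ and $R=\End_{X'\wedge A}(M')$. As a pointed $A$-module $R$ is $X'\wedge\End(F)\wedge A$, so it contains an $x$-element $f$ by \eqref{crit}. By Lemma \ref{unique}(b) we may assume that $f\wedge1=1\wedge f$ in $\pi_*(R\wedge_AR^{op})$. This ring acts on $\pi_*\Hom_{X\wedge A}(M',M')$. Hence $f$ commutes, up to $X\wedge A$-linear homotopy, with every $X\wedge A$-linear self map of $M'$. In particular $rf=fr$ for \emph{every} choice of $j$.

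Let $D=dp^a$ be the degree of $f$. After a suspension, $F$ has its cells in dimensions $0$ to $w$. Choose $j$ with $2kp^j\geqslant D+w$, and put $M=X_j\wedge F\wedge A$. The obstruction to restricting $f$ to $M$ is the $X\wedge A$-linear map
\[
\theta\colon\Sigma^DM\xrightarrow{\ \iota\ }\Sigma^DM'\xrightarrow{\ f\ }M'\longrightarrow M'/M .
\]
We have $\bar r\theta=rf\iota=fr\iota=0$, so $\theta$ lifts to $\mathrm{fib}(\bar r)\wedge F\wedge A$. The cells of $\Sigma^DM$ have dimension at most
\[
D+w+2k(p^j-1)\leqslant4kp^j-2 .
\]
By \eqref{conn}, $\theta=0$. So there is $g\in\pi_D\End_{X\wedge A}(M)$ with $\iota g=f\iota$.

We check that $g$ is an $x$-element. Applying $P\wedge_{MU}-$ to \eqref{free} shows that $P\wedge\iota$ has an $X$-linear retraction. As $M$ is compact, the map
\[
\iota_*\colon P_*\Hom_{X\wedge A}(M,M)\to P_*\Hom_{X\wedge A}(M,M')
\]
is injective. It sends both the Hurewicz image of $g$ and the class $x^{p^a}\cdot1$ to $x^{p^a}\cdot\iota$. So these two are equal.

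Forgetting the action of $X$, we see that $X_j\wedge F$ is periodic. By Lemmas \ref{gen} and \ref{thick}, so is $X\wedge F$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{self}]
Start from Lemma \ref{start} and apply Lemma \ref{step} until $k=1$. Then use \eqref{crit} with $X=S^0$.
\end{proof}

\section{An element of filtration $p$ in the $HFPSS$}

Let $\xi\in\pi_1B$ be the bottom cell of the $2$-skeleton $B^{(2)}=S^1\cup_pe^2$. Since $p\beta_1=0$, there is a stable class $\Theta\in\pi_{pq}B^{(2)}$ which projects to $\beta_1$ on the top cell. Define
\[
z=\Theta\circ\xi^{\circ(n-1)}\in\pi_{pq+p-2}B_n .
\]
Letting $\lambda\in\F_p^\times$ act on the last factor shows that $\lambda_*z=\lambda z$. Thus $z\in\pi_*Z$. We will show that $\chi(z)\neq0$, beginning with a calculation in group cohomology.

Write $J_i$ for the indecomposable $\F[C_p]$-module of dimension $i$.

\begin{lemma}\label{det}
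Let $e\in H^1(C_p;J_{p-2})$ be the class of an extension $0\to J_{p-2}\to J_{p-1}\to\F\to0$. Then $e^{p-2}\neq0$ in $H^{p-2}(C_p;\Lambda^{p-2}J_{p-2})$.
\end{lemma}

\begin{proof}
Let $I\cong J_{p-1}$ be the augmentation ideal. Let $\epsilon\in H^1(C_p;I)$ be the class of $0\to I\to\F[C_p]\to\F\to0$. Dividing the first two terms by the norm element gives the extension in the statement, up to isomorphism. So $e$ is the image of $\epsilon$ under a surjection $I\to J_{p-2}$.

For $0<i<p$ there is an exact sequence
\[
0\to\Lambda^iI\to\Lambda^i\F[C_p]\to\Lambda^{i-1}I\to0
\]
whose connecting map is multiplication by $\pm\epsilon$. The middle term is free, because $C_p$ acts freely on the set of $i$-element subsets of $C_p$. The connecting maps are thus isomorphisms in Tate cohomology, and $\epsilon^{p-2}\neq0$ in $H^{p-2}(C_p;\Lambda^{p-2}I)$.

Now $\Lambda^{p-2}I\cong I^*\cong J_{p-1}$, and this module maps onto $\Lambda^{p-2}J_{p-2}\cong\F$. For odd $s$ and $i<p$, the group $H^s(C_p;J_i)$ is the group of coinvariants of $J_i$. A surjection $J_{p-1}\to\F$ is therefore bijective on $H^{p-2}$, and the lemma follows.
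\end{proof}

Choose $\gamma\in\pi_2(S^0/p\wedge B^{(2)})$ which projects to the bottom cell of $S^0/p\wedge S^2$. Its image in $\kappa_2B$ is a unit multiple of $\gamma_1$.

\begin{lemma}\label{lead}
The element $\chi(\gamma\circ\xi^{\circ(n-1)})\in\pi_{n+1}(E^h\wedge S^0/p)$ has filtration $n-1$. Its leading term is nonzero in $H^{n-1}(C_p;E_*/\m)$.
\end{lemma}

\begin{proof}
The reduced homology $E^\vee_*B$ is finite free and even, with reduction $\kappa_*B$ \cite[Proposition 8.4]{HoSt}. So $\xi$ has filtration at least $1$ in \eqref{ss}. Up to sign, its leading term $[\xi]$ is the class of the extension
\begin{equation}\label{ext}
0\to E^\vee_*B\to E^\vee_*(B/S^1)\to E_*S^2\to0 .
\end{equation}
Use powers of $u$ to put all classes in degree $0$, and define
\[
\phi(h_1,\dots,h_{n-1})=\chi(\gamma_1\circ h_1\circ\cdots\circ h_{n-1})\in\F,\qquad h_i\in\kappa_0B .
\]
By multiplicativity, our element has filtration at least $n-1$. Its leading term modulo $\m$ is a unit multiple of $\phi_*([\xi]^{n-1})$.

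Let $Q$ be the quotient of $\kappa_0B$ by $\gamma_1$ and the decomposables. By Theorem \ref{EM}(a) it is spanned by $\gamma_p,\dots,\gamma_{p^{n-1}}$. The Honda formal group law is additive below degree $p^n$. Hence $y^p,\dots,y^{p^{n-1}}$ are primitive in $\kappa^0(B_+)=\F[y]/(y^{p^n})$, and they form a basis of $Q^*$. By Lemma \ref{alt}, $\phi$ factors through the one-dimensional space $\Lambda^{n-1}Q$. The induced map $\Lambda^{n-1}Q\to\F$ is an isomorphism, because $\phi(\gamma_p,\dots,\gamma_{p^{n-1}})=\chi(x)\neq0$.

It remains to find the image of $[\xi]$ in $H^1(C_p;Q)$. The space $B$ is the circle bundle of the $p$-th power of the canonical line bundle over $\mathbb{C}P^\infty$, and $\xi$ is the inclusion of a fibre. So the cofibre of $B/S^1\to\mathbb{C}P^\infty$ is the Thom space with its bottom cell collapsed. This gives
\[
E^0(B/S^1)=yE^0[[y]]/(y\cdot[p](y)),\qquad\kappa^0(B/S^1)=y\F[[y]]/(y^{p^n+1}).
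\]
In the second group, the image of $\kappa^0S^2$ is spanned by $y^{p^n}$.

A generator $g$ of $C_p$ acts by substituting an automorphism of the formal group,
\[
g(y)\equiv y+a_1y^p+\cdots+a_{n-1}y^{p^{n-1}}\pmod{y^{p^n}}.
\]
Here $a_1\neq0$. Indeed $\mathbb{Q}_p(g)$ is totally ramified of degree $n$, so $g-1$ is a uniformizer of the endomorphism ring. For $1\leqslant i\leqslant n$ we get
\[
g(y^{p^i})=y^{p^i}+a_1^{p^i}y^{p^{i+1}}+\cdots+a_{n-i}^{p^i}y^{p^n}\quad\text{in }\kappa^0(B/S^1).
\]
The span $W$ of $y^p,\dots,y^{p^n}$ is therefore a submodule isomorphic to $J_n=J_{p-1}$, and $W/\F y^{p^n}=Q^*$.

Dually, the reduction of \eqref{ext} maps onto $0\to Q\to W^*\to\F\to0$, which is an extension as in Lemma \ref{det}. Since $n-1=p-2$, that lemma gives $\phi_*([\xi]^{n-1})\neq0$. By \eqref{sparse} the leading term is not a boundary.
\end{proof}

\begin{proposition}\label{detect}
The element $\chi(z)\in\pi_*E^h$ has filtration $p$. Its leading term is nonzero in $H^p(C_p;E_*/\m)$.
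\end{proposition}

\begin{proof}
The class $\Theta$ is torsion and of even degree, while $E^\vee_*B$ is torsion free and even. So $\Theta$ has filtration at least $2$, and $\chi(z)$ has filtration at least $2+(n-1)=p$.

Let a bar denote reduction modulo $p$. In $\pi_*(S^0/p\wedge B^{(2)})$, the difference $\bar\Theta-\beta_1\gamma$ vanishes on the top cell of $B^{(2)}$. Thus $\bar\Theta=\beta_1\gamma+\mu\xi$ for some $\mu\in\pi_{pq-1}(S^0/p)$, and
\[
\overline{\chi(z)}=\beta_1\cdot\chi(\gamma\circ\xi^{\circ(n-1)})+\mu\cdot\chi(\xi^{\circ n}).
\]
The element $\chi(\xi^{\circ n})\in\pi_nE^h$ has filtration at least $n$. Since $n$ is even and $2p\nmid2n$, Theorem \ref{HM}(a) gives $H^n(C_p;E_{2n})=0$. Its filtration is thus at least $n+1$. The class $\mu$ has odd degree, so its filtration is positive. Hence the second summand has filtration greater than $p$.

By Theorem \ref{HM}(a), multiplication by $\beta$ is bijective on $H^s(C_p;E_*/\m)$ for $s>0$. By Lemma \ref{lead}, the first summand therefore has a leading term in filtration $p$ which is nonzero modulo $\m$. By \eqref{sparse}, leading terms in this filtration are unique, and the proposition follows.
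\end{proof}

\section{The proof of Theorem A}

We need two lemmas on the map produced by the descent. Let $F$ be a finite complex of type $n$.

The action of $\F_p^\times$ decomposes $\pi_*(\End(F)\wedge A)$ by weight. Since $x^{p^a}$ has weight one, the weight one component of the element in Proposition \ref{self} is again an $x$-element. Its $p^i$-th powers also have weight one. Each of these elements is a map
\begin{equation}\label{fmap}
f\colon\Sigma^DF\to Z\wedge F,\qquad D=dp^a,
\end{equation}
which induces multiplication by $x^{p^a}$ in $K(n)$-homology.

\begin{lemma}\label{equiv}
The map $L_n^f(f)$ is an equivalence.
\end{lemma}

\begin{proof}
The source and target of $f$ are $T(i)$-acyclic for $i<n$. So it suffices to show that the cofibre $C$ of $L_{T(n)}(f)$ vanishes. It is $K(n)$-acyclic, since $x^{p^a}$ generates $K(n)_*Z$. It is $T(n)$-locally dualizable by Theorem \ref{EM}(b). Hence $\End(C)\simeq L_{T(n)}(C^\vee\wedge C)$ is $K(n)$-acyclic.

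The ring spectrum $\End(C)\wedge L_n^f\End(F)$ is then $K(i)$-acyclic for all $0\leqslant i\leqslant\infty$. By the nilpotence theorem it is zero. So $\End(C)$ is both $T(n)$-acyclic and $T(n)$-local, and $C=0$.
\end{proof}

\begin{lemma}\label{scalar}
Suppose that $g\in\pi_*(E^h\wedge\End(F))$ maps to a unit of $\kappa_*$ times the identity in $\kappa_*\End(F)$. Then for large $i$ there is a unit $c\in\pi_*E^h$ with $g^{p^i}=c\wedge1$.
\end{lemma}

\begin{proof}
After passing to a $p^2$-th power, the degree of $g$ is divisible by $2p^2$. By Theorem \ref{HM}(b), a Teichm\"uller multiple $c_0$ of a power of $\varpi$ has the same image as $g$ in $\kappa_*\End(F)$.

Let $M$ be the telescope of multiplication by $g-c_0$ on $E^h\wedge\End(F)$. Then $\kappa\wedge_{E^h}M=0$. The homotopy of the $E$-module $E\wedge_{E^h}M$ is $\m$-power torsion, and the quotient of this module by the regular sequence generating $\m$ is zero. Hence $E\wedge_{E^h}M=0$. By Theorem \ref{HM}(d),
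\[
M\simeq(E\wedge_{E^h}M)_{hC_p}=0 .
\]
So $g-c_0$ is nilpotent. As $c_0$ is central, Lemma \ref{unique}(a) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Theorem \ref{EM}(b), $Z\simeq Z\wedge C^f_{n-1}S^0$. So there are a finite complex $F$ of type $\geqslant n$, a map $\pi\colon F\to S^0$ and a class $\tilde z\in\pi_*(Z\wedge F)$ with $(1\wedge\pi)\tilde z=z$. Since $\chi(z)\neq0$ we have $E^h\wedge F\neq0$, so $F$ has type exactly $n$.

Take $f$ as in \eqref{fmap}. Take also a $v_n$ self map $v$ of $F$ which acts on $K(n)_*F$ as a power of $v_n$ \cite{HS}. The image of $(\chi\wedge1)f$ in $\kappa_*\End(F)$ is $\chi(x)^{p^a}$, which is a unit by Lemma \ref{chi}. By Lemma \ref{scalar}, after replacing $f$ and $v$ by $p^i$-th powers, there are units $c,c'\in\pi_*E^h$ such that
\[
(\chi\wedge1)f=c\wedge1,\qquad v=c'\wedge1\qquad\text{in }\pi_*(E^h\wedge\End(F)).
\]

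By Lemma \ref{equiv}, there is $y'\in\pi_*L_n^fF$ which $L_n^f(f)$ carries to the image of $\tilde z$. As $L_n^fF=v^{-1}F$, some $v^{t_0}y'$ is the image of an element $y_0\in\pi_*F$. Define
\[
\omega_t=\pi\circ v^t\circ y_0\in\pi_*S^0,\qquad t\geqslant0 .
\]

Write $h$ for the $E^h$-Hurewicz map. The spectrum $E^h\wedge F$ is $L_n^f$-local, so $h(y')$ is defined and $c\cdot h(y')=(\chi\wedge1)\tilde z$. Therefore $h(v^ty_0)=c^{-1}(c')^{t+t_0}(\chi\wedge1)\tilde z$. Applying $\pi$ gives
\begin{equation}\label{main}
h(\omega_t)=c^{-1}(c')^{t+t_0}\,\chi(z)\in\pi_*E^h .
\end{equation}

By Proposition \ref{detect}, $h(\omega_t)$ has filtration $p$, with leading term nonzero modulo $\m$. For $0\leqslant i\leqslant(p-3)/2$, the element $h(\beta_1^i\omega_t)$ then has a nonzero leading term in filtration $p+2i\leqslant2p-3$. By \eqref{sparse} it is nonzero.

The image of $\beta_1^i\omega_t$ in $\pi_*EO_{p-1}$ has the same filtration. Its leading term is thus a unit multiple of $\alpha\beta^{\,i+(p-1)/2}\Delta^{m_t}$ for some $m_t$. The degrees of the $\omega_t$ form an arithmetic progression with difference $|v|>0$. So $m_t=m+t\ell$ with $\ell=|v|/(npq)$.
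\end{proof}

\begin{proof}[Proof of Theorem B]
Put $j_0=(p-1)/2$. Let $2e-p$ be the degree of $\omega_t$, so that its leading term lies in $H^p(G;E_{2e})$. The $\Sigma_p$-extended power $D_pS^{2e-p}$ has its bottom cell in dimension $p(2e-p)+p-2=2pe-2(pj_0+1)$. Let $\omega'_t\in\pi_*S^0$ be the restriction to this cell of
\[
D_pS^{2e-p}\xrightarrow{D_p\omega_t}D_pS^0\longrightarrow S^0 .
\]

The image of $\omega_t$ lifts to $(\tau_{\geqslant2e}E)^{hG}$. The $E_\infty$ structure gives an equivariant map $D_p(\tau_{\geqslant2e}E)\to\tau_{\geqslant2pe}E$. So the image of $\omega_t'$ lifts to $(\tau_{\geqslant2pe}E)^{hG}$, and has a leading term in $H^{2(pj_0+1)}(G;E_{2pe})$.

To evaluate this term, restrict to $C_p$ and reduce modulo $\m$. The composite $D_p(\tau_{\geqslant2e}E)\to\Sigma^{2pe}H\F$ is determined by its effect on the bottom homotopy group. It therefore factors equivariantly through the standard map $D_p(\Sigma^{2e}H\F)\to\Sigma^{2pe}H\F$. On the bottom cell of $D_pS^{2e-p}$, the standard map defines the Steenrod operation $Q_0P^{j_0}$ on $H^{2j_0+1}(BC_p;\F)$, up to a unit \cite{May}.

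Write $H^*(BC_p;\F)=\F[a,b]/(a^2)$ with $b=Q_0a$. The leading term of $\omega_t$ reduces to $\lambda ab^{j_0}$ with $\lambda\neq0$, and
\[
Q_0P^{j_0}(\lambda ab^{j_0})=\lambda^pb^{pj_0+1}\neq0 .
\]
So the leading term of $\omega_t'$ is nonzero. By its bidegree it is a unit multiple of $\beta^{pj_0+1}\Delta^{p(m+t\ell)}$. Multiply by powers of $\beta_1$ and apply Theorem \ref{HM}(c).
\end{proof}

\begin{proof}[Proof of Corollary C]
The first assertion follows from Theorems A and B. The elements $\beta_1^i\omega_t$ form $v_n$-periodic families, and they realize every odd $s$ with $p\leqslant s\leqslant2p-3$. Larger odd $s$ are excluded by Theorem \ref{HM}(c).

For the lower bound, an element that factors through a complex of type $n$ factors through
\[
C^f_{n-1}S^0\to\cdots\to C^f_0S^0\to S^0 .
\]
We have $E_*C_i^fS^0=\Sigma^{-i-1}E_*/(p^\infty,\dots,v_i^\infty)$. So each of these $n$ maps is zero in $E$-homology by parity. Each therefore raises filtration in the spectral sequence for $(E\wedge-)^{hG}$. Hence $s\geqslant n=p-1$, and $s\geqslant p$ if $s$ is odd.
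\end{proof}

We end with some comments on the exponents. In the proof of Theorem A, the degrees of $c$ and $c'$ are divisible by $2p^2$. Comparing degrees in \eqref{main} gives
\[
m+t\ell\equiv\frac{p-3}{2}\pmod p .
\]
This agrees with the Hopkins--Miller differentials, according to which $\alpha\beta^j\Delta^i$ is a permanent cycle unless $i\equiv-1\pmod p$. For $p=3$ the $\omega_t$ lie in degrees $13$ modulo $72$, in agreement with \cite{BS}.

Our proof gives no bound on the period $\ell$, and it does not determine the whole Hurewicz image. In particular it does not decide whether a power of $\beta_1$ that is detected by $EO_{p-1}$ starts a periodic family of its own. We expect that one does.

\medskip
{\bf Conjecture:} For every odd prime $p$, the element $\beta_1^{(p-1)^2}$ factors through a finite complex of type $p-1$.

\end{document}
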